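\documentclass[11pt, leqno]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\W}{\mathbf W}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Gradient estimates for $k$-Hessian equations]{Sharp gradient potential estimates for $k$-Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using non-convex test functions in a two-point maximum principle, we bound the gradient of a $k$-convex function pointwise by a Wolff potential of its $k$-Hessian measure. This is the gradient counterpart of Labutin's potential estimate, and for $k<n$ the potential is optimal. Wherever the potential is finite, the function has a unique tangent cone, which is the support function of a convex set of dimension at most $k-1$. It follows that solutions of $S_k(D^2u)=f$ are locally Lipschitz when $f\in L^{n/k,1/k}$, and that no larger second index suffices. At the boundary the threshold is different. For every $k\geq 2$, solutions of the Dirichlet problem on a uniformly $(k-1)$-convex domain are globally Lipschitz for all $f\in L^p$ exactly when $p>\frac{n+1}{2}$.
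\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The subject of this note is the gradient of $k$-convex solutions (see Definition \ref{kconv}) to the $k$-Hessian equation
\begin{equation}\label{Hk}
S_k(D^2u)=\mu\quad\text{in }\Omega.
\end{equation}
Here $\Omega\subset\R^n$ $(n\geq2)$ is a domain, $1\leq k\leq n$, $S_k(A)$ is the $k$th elementary symmetric function of the eigenvalues of $A$, and $\mu$ is a nonnegative Radon measure. When $k=1$, (\ref{Hk}) is the Poisson equation, and $Du$ is controlled by a Riesz potential of $\mu$. When $k=n$, it is the Monge-Amp\`ere equation, and $Du$ is controlled in the interior by convexity alone.

For the intermediate values of $k$, the following estimates are known.
\begin{enumerate}
\item[(1)] For $k\leq n/2$, Labutin \cite{La} estimated the value $u(x)$ from both sides in terms of the Wolff potential
\[\int_0^R\Big(\frac{\mu(B_r(x))}{r^{n-2k}}\Big)^{1/k}\frac{dr}{r}.\]
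\item[(2)] Trudinger and Wang \cite{TW2} proved that $Du\in L^q_{loc}$ for all $q<\frac{nk}{n-k}$.
\item[(3)] Let $\mu=f\,dx$. If $f^{1/k}$ is Lipschitz, then $u$ is locally Lipschitz, by Trudinger \cite{T2} and Chou and Wang \cite{CW}. If $f\in L^p$ with $p>\max\{1,\frac{n}{2k}\}$, then $u$ is locally H\"older continuous with every exponent below $\min\{1,2-\frac{n}{kp}\}$; see \cite{T2}.
\end{enumerate}

For quasilinear equations of $p$-Laplace type, the analogue of (1) is the theorem of Kilpel\"ainen and Mal\'y \cite{KM}. It was lifted to the gradient by Mingione \cite{M}, Duzaar and Mingione \cite{DM}, and Kuusi and Mingione \cite{KuM}; see \cite{DKM} for uniformly elliptic fully nonlinear equations. These works rest on the H\"older continuity of the gradient for the homogeneous equation. That property fails for (\ref{Hk}) as soon as $k\geq2$, since $|x_1|$ is a solution with $\mu=0$. To our knowledge, it has remained open whether Labutin's estimate has a counterpart for the gradient. For $1<k<n$, we also know of no local Lipschitz bound in terms of an $L^p$ norm of $f$.

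Our first theorem settles both questions. We write $\avg_B$ for the mean value over $B$, and
\[\W(x,R):=\int_0^R\Big(\frac{\mu(B_r(x))}{r^{n-k}}\Big)^{1/k}\frac{dr}{r}.\]
In the customary notation, this is the Wolff potential $\W^{\mu}_{\frac{k}{k+1},k+1}(x,R)$.

\begin{thm}[Gradient potential estimate]\label{main}
Let $u$ be a $k$-convex solution to (\ref{Hk}). Let $B_R(x)\subset\Omega$ and $c\in\R$, and suppose that
\[\Lambda(x,R):=\W(x,R)+\frac1R\avg_{B_R(x)}|u-c|<\infty.\]
Then $u(x)>-\infty$, and
\begin{equation}\label{onesided}
u(y)-u(x)\leq C(n,k)\Lambda(x,R)|y-x|\quad\text{for all }y\in B_{R/8}(x).
\end{equation}
Consequently, for almost every $x\in\Omega$ and every ball $B_R(x)\subset\Omega$,
\begin{equation}\label{gradest}
|Du(x)|\leq C(n,k)\Big(\W(x,R)+\frac1R\avg_{B_R(x)}|u-c|\Big).
\end{equation}
\end{thm}

The example $|x_1|$ rules out differentiability at the points where $\W$ is finite. The next theorem shows that, to first order, only the singularities of convex functions can occur there.

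\begin{thm}[Convex tangent cones]\label{cone}
Let $u$ be a $k$-convex solution to (\ref{Hk}), and suppose that $\W(x,R)<\infty$ for some $R>0$. Then there is a unique compact convex set $K_x\subset\R^n$ whose support function $h_x$ satisfies
\[\avg_{z\in B_r(0)}|u(x+z)-u(x)-h_x(z)|=o(r)\quad\text{as }r\to0.\]
Moreover, $u(x+z)\leq u(x)+h_x(z)+o(|z|)$ as $z\to0$, and $\dim K_x\leq k-1$.
\end{thm}

The bound on the dimension is attained by $u(x)=(x_1^2+\cdots+x_{k-1}^2)^{1/2}$, for which $\mu=0$.

For $k<n$ and $\gamma>0$, the Lorentz space $L^{n/k,\gamma}$ consists of the functions $f$ with
\[\int_0^\infty\big(s^{k/n}f^{**}(s)\big)^\gamma\frac{ds}{s}<\infty,\quad\text{where }f^{**}(s):=\sup_{|E|\leq s}\frac1s\int_E|f|.\]
The two theorems have the following consequences.

\begin{cor}\label{CZ}
Let $k<n$, and let $u$ be a $k$-convex solution to (\ref{Hk}).
\begin{enumerate}
\item[(i)] $Du$ belongs locally to weak $L^{\frac{nk}{n-k}}$.
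\item[(ii)] If $\mu=f\,dx$ with $f\in L^p_{loc}$ and $1<p<n/k$, then $Du\in L^{\frac{nkp}{n-kp}}_{loc}$.
\item[(iii)] Let $\mu=f\,dx$ with $f\in L^{n/k,1/k}_{loc}$, for instance $f\in L^p_{loc}$ with $p>n/k$. Then $u$ is locally Lipschitz, and
\[u(x+z)=u(x)+h_x(z)+o(|z|)\quad\text{at every }x\in\Omega.\]
The map $x\mapsto K_x$ is upper semicontinuous. In particular, $Du$ is continuous on the set where it exists.
\end{enumerate}
\end{cor}

Part (i) is the endpoint of (2), and it is attained by the fundamental solution. For $k=1$, part (iii) is the $C^1$ regularity for $\Delta u\in L^{n,1}$ that goes back to Stein \cite{S}. The exponent $1/k$ in $\W$ and in (iii) cannot be raised.

\begin{prop}[Optimality of the potential]\label{opt}
Let $k<n$. There is a continuous $k$-convex solution $u$ to (\ref{Hk}) in a ball $B$ centered at the origin, with $\mu=f\,dx$, such that $Du$ is unbounded near the origin while, for every $\gamma>1/k$,
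\[f\in L^{n/k,\gamma}(B)\quad\text{and}\quad\sup_{x}\int_0^\infty\Big(\frac{\mu(B_r(x)\cap B)}{r^{n-k}}\Big)^{\gamma}\frac{dr}{r}<\infty.\]
\end{prop}

\begin{rem}
For the $p$-Laplacian with $p\geq 2$, the Wolff potential can be replaced by a power of a Riesz potential \cite{KuM}. The case $\gamma=1$ of Proposition \ref{opt} shows that there is no such improvement of Theorem \ref{main} for $2\leq k<n$.
\end{rem}

The proof of Theorem \ref{global}(ii) below uses an idea of Le \cite{Le}. To obtain sharp boundary estimates for Monge-Amp\`ere equations, he compared solutions with smooth supersolutions that need not be convex, since they are only used at a point of contact; see \cite{Gu,N} for later work on such boundary estimates. For the interior estimates, we apply test functions to the increment $v(x+se)-v(x)$ of a solution to the homogeneous equation, and we make use of their non-convexity. At a contact point, it forces $D^2v$ to have a negative eigenvalue, and this supplies the missing ellipticity. The outcome, Proposition \ref{stab}, says that a Lipschitz bound with constant $L$ and additive error $\e$ improves to a true Lipschitz bound with constant $L+C\e$. Because the coefficient of $L$ is exactly $1$, this estimate can be iterated over infinitely many scales. It takes the place of the $C^{1,\alpha}$ estimate.

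Several other ingredients have a history. Concave test functions in doubled variables are due to Ishii and Lions \cite{IL}, and our choice of directions is the coupling by reflection of \cite{LR}. The gain of ellipticity from a negative eigenvalue underlies the gradient estimates in \cite{CW,T2}. Comparisons with solutions of the homogeneous equation on shrinking balls appear in \cite{T2,La,DM}.

Our last result concerns the boundary, where the threshold $n/k$ of Corollary \ref{CZ} is replaced by a larger one that does not depend on $k$.

\begin{thm}[Sharp global Lipschitz estimate]\label{global}
Let $2\leq k\leq n$, and let $\Omega$ be a bounded, smooth, uniformly $(k-1)$-convex domain. For $0\leq f\in L^p(\Omega)$ with $p\geq\frac{n+1}{2}$ and $\varphi\in C^\infty(\overline\Omega)$, let $u\in C(\overline\Omega)$ be the $k$-convex solution to
\begin{equation}\label{Dir}
S_k(D^2u)=f\quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\p\Omega.
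\end{equation}
\begin{enumerate}
\item[(i)] If $p>\frac{n+1}{2}$, then
\[\|Du\|_{L^\infty(\Omega)}\leq C(n,k,p,\Omega)\Big(\|f\|_{L^p(\Omega)}^{1/k}+\|\varphi\|_{C^2(\overline\Omega)}\Big).\]
\item[(ii)] On every such domain, there is $f\in L^{\frac{n+1}{2}}(\Omega)$ for which the solution with $\varphi=0$ is not Lipschitz on $\overline\Omega$.
\end{enumerate}
\end{thm}

Section \ref{pre} collects the facts on Hessian measures that we need. Section \ref{test} introduces the test functions and treats the homogeneous equation. Theorems \ref{main} and \ref{cone} and Corollary \ref{CZ} are proved in Section \ref{mainsec}, and Theorem \ref{global} in Section \ref{bdry}. Section \ref{optsec} contains the example for Proposition \ref{opt}.

\section{Admissible functions, and Hessian measures}\label{pre}

Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$ and $k$. Balls without a specified center are centered at the origin, and $tB$ is the ball concentric with $B$ whose radius is $t$ times that of $B$.

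\subsection{The cone $\Gamma_k$ and smooth solutions}
Let $\Gamma_k$ be the set of symmetric matrices $A$ with $S_j(A)\geq0$ for $1\leq j\leq k$. We use the following standard facts; see \cite{Ga,CNS,W}. The set $\Gamma_k$ is a closed convex cone. It is invariant under orthogonal conjugation and contains the nonnegative matrices. Its interior consists of the $A\in\Gamma_k$ with $S_k(A)>0$. Each $A\in\Gamma_k$ has at least $k$ nonnegative eigenvalues. The polarization of $S_k$ is nonnegative on $(\Gamma_k)^k$, and
\begin{equation}\label{superadd}
S_k(A+B)^{1/k}\geq S_k(A)^{1/k}+S_k(B)^{1/k}\quad\text{for }A,B\in\Gamma_k.
\end{equation}

A $C^2$ function is $k$-convex if its Hessian lies in $\Gamma_k$. As in \cite{Le}, the supersolution in the comparison principle does not have to be admissible.

\begin{lem}[Comparison principle]\label{comp}
Let $G$ be a bounded open set, and let $v,\psi\in C^2(G)\cap C(\overline G)$, with $v$ being $k$-convex. If $S_k(D^2\psi)\leq S_k(D^2v)$ in $G$ and $v\leq\psi$ on $\p G$, then $v\leq\psi$ in $G$.
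\end{lem}
\begin{proof}
At an interior maximum of $v+\e|x|^2-\psi$ with $\e>0$, we would have $D^2\psi\geq D^2v+2\e I$. Then $S_k(D^2\psi)>S_k(D^2v)$ by (\ref{superadd}), which is excluded. Now let $\e\to0$.
\end{proof}

A smooth domain is uniformly $(k-1)$-convex if the first $k-1$ elementary symmetric functions of the principal curvatures of its boundary are positive. On a bounded domain of this type, (\ref{Dir}) has a $k$-convex solution in $C^\infty(\overline\Omega)$ whenever $f,\varphi\in C^\infty(\overline\Omega)$ and $f>0$ on $\overline\Omega$; see \cite{CNS,T1}. We call it the classical solution.

\subsection{Hessian measures}

\begin{defn}[$k$-convex functions]\label{kconv}
An upper semicontinuous function $u:\Omega\to[-\infty,\infty)$, $u\not\equiv-\infty$, is \emph{$k$-convex} if $D^2q\in\Gamma_k$ for each quadratic polynomial $q$ such that $u-q$ has a finite local maximum.
\end{defn}

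Such functions are subharmonic, and their standard radial mollifications are smooth, $k$-convex, and decrease to $u$. Trudinger and Wang \cite{TW2} attached to each $k$-convex function a Radon measure $\mu_k[u]$. It equals $S_k(D^2u)\,dx$ where $u$ is $C^2$, and $\mu_k[u_m]\to\mu_k[u]$ weakly whenever $u_m\to u$ in $L^1_{loc}$. Equation (\ref{Hk}) means that $\mu_k[u]=\mu$.

We also need two results from \cite{TW1}. On a bounded domain, a $k$-convex function in $C(\overline\Omega)$ is determined by its boundary values and its Hessian measure. If $u$ is continuous and $k$-convex in $B_{2r}$, then
\begin{equation}\label{CLN}
\mu_k[u](B_r)\leq Cr^{n-2k}\big(\osc_{B_{2r}}u\big)^k.
\end{equation}

The next estimate is classical, and we include its short proof.

\begin{lem}\label{L1}
Let $w\in C^\infty(\overline{B_r})$ be $k$-convex, with $w=0$ on $\p B_r$. Then
\[\avg_{B_r}|w|\leq Cr\Big(r^{k-n}\int_{B_r}S_k(D^2w)\Big)^{1/k}.\]
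\end{lem}
\begin{proof}
By scaling, let $r=1$. The matrix $S_k^{ij}:=\p S_k/\p a_{ij}$, evaluated at $D^2w$, is divergence free \cite{R}. On $\p B_1$, the tangential Hessian of $w$ is $w_\nu I$, where $w_\nu\geq0$ is the outer normal derivative. Hence
\[k\int_{B_1}S_k(D^2w)=\int_{\p B_1}S_k^{ij}\nu_i\nu_j\,w_\nu=\binom{n-1}{k-1}\int_{\p B_1}w_\nu^k.\]
Since $w\leq 0$ and $\Delta w\geq0$, we also have
\[2n\int_{B_1}|w|=\int_{B_1}(1-|x|^2)\Delta w\leq\int_{\p B_1}w_\nu.\]
H\"older's inequality finishes the proof.
\end{proof}

\section{Non-convex test functions and the homogeneous equation}\label{test}

An orthogonal projection $P$ of rank $k$ lies in the interior of $\Gamma_k$. We fix $\theta=\theta(n,k)\in(0,1)$ such that
\begin{equation}\label{theta}
\frac1kP-2\theta I\in\Gamma_k\quad\text{for all such }P.
\end{equation}
The following lemma is the core of the note.

\begin{lem}[Contact with a non-convex test function]\label{touch}
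Let $v$ be smooth and $k$-convex, $|e|=1$, and $L\in\R$. Let $g\in C^2(\R)$ and $q\in C^2(\R^n)$. Suppose that
\[(x,s)\longmapsto v(x+se)-v(x)-Ls-g(s+q(x))\]
has a local maximum at $(x,s)\in\R^n\times\R$, and that at this point
\[a:=-g''>0\quad\text{and}\quad g'D^2q\leq\theta aI.\]
Then $S_k(D^2v(x))\geq(\theta a)^k$.
\end{lem}
\begin{proof}
Put $X=D^2v(x)$, $Y=D^2v(x+se)$ and $b=Dq(x)$. The second derivative test in the direction $(\xi,t)$ gives
\begin{equation}\label{second}
\langle X\xi,\xi\rangle+\theta a|\xi|^2\geq\langle Y(\xi+te),\xi+te\rangle+a(t+b\cdot\xi)^2.
\end{equation}
The choice $\xi=0$ shows that $\langle Ye,e\rangle\leq-a$.

Let $O=I-2e\otimes e$ be the reflection across $e^\perp$. We average (\ref{second}) over the two values $t=0$ and $t=-2e\cdot\xi$. Since
\[\tfrac12\big[(b\cdot\xi)^2+(b\cdot\xi-2e\cdot\xi)^2\big]\geq(e\cdot\xi)^2,\]
we obtain
\begin{equation}\label{XZ}
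X+\theta aI\geq Z+a\,e\otimes e,\quad\text{where }Z:=\tfrac12(Y+OYO)\in\Gamma_k.
\end{equation}

The vector $e$ is an eigenvector of $Z$, with eigenvalue $\lambda=\langle Ye,e\rangle\leq-a$. Choose orthonormal eigenvectors $e_1,\dots,e_k$ of $Z$ with eigenvalues $\lambda_i\geq0$. Exchanging the eigenvalues $\lambda$ and $\lambda_i$ gives the matrix
\[Z+(\lambda_i-\lambda)(e\otimes e-e_i\otimes e_i)\in\Gamma_k.\]
As $\lambda_i-\lambda\geq a$, the convexity of $\Gamma_k$ yields $Z+a(e\otimes e-e_i\otimes e_i)\in\Gamma_k$. Averaging over $i$, we get
\[Z+a\,e\otimes e-\frac akP\in\Gamma_k,\quad\text{where }P=\sum_{i=1}^ke_i\otimes e_i.\]
Together with (\ref{theta}) and (\ref{XZ}), this gives $X-\theta aI\in\Gamma_k$. The conclusion follows from (\ref{superadd}).
\end{proof}

For an open set $G$, let $\cH(G)$ be the class of locally uniform limits of $k$-convex functions $v_m\in C^\infty(G)$ with $S_k(D^2v_m)\to0$ uniformly. This class is preserved by rescalings and by the addition of constants. A diagonal argument shows that it is closed under locally uniform convergence.

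\begin{lem}[Two-point comparison]\label{twopoint}
Let $v\in\cH(B_3)$, $|e|=1$, $L\in\R$, and $Q=\overline{B_\delta}\times[0,1]$ with $0<\delta\leq1$. Let $g$ and $q$ be smooth functions with
\[g''(s+q(x))<0\quad\text{and}\quad g'(s+q(x))D^2q(x)\leq\theta|g''(s+q(x))|I\quad\text{on }Q.\]
If the inequality
\[v(x+se)-v(x)\leq Ls+g(s+q(x))\]
holds on $\p Q$, then it holds on $Q$.
\end{lem}
\begin{proof}
Suppose not. For large $m$, the function $v_m(x+se)-v_m(x)-Ls-g(s+q(x))$ then attains its maximum over $Q$ at an interior point. There $S_k(D^2v_m)\geq(\theta\min_Q|g''|)^k$ by Lemma \ref{touch}. This is impossible for large $m$.
\end{proof}

We now apply this with two test functions. The first one gives a gradient bound, and the second one is of Hopf type.

\begin{prop}[Stability of gradient bounds]\label{stab}
Let $B$ be a ball of radius $r$, and let $v\in\cH(B)$. Then $v$ is locally Lipschitz. Moreover, let $|e|=1$, $L\in\R$ and $\e\geq0$, and suppose that
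\[v(x+se)-v(x)\leq Ls+\e\quad\text{whenever }s\geq0\text{ and }x,\,x+se\in B.\]
Then
\[D_ev\leq L+C\e/r\quad\text{a.e. in }\tfrac23B.\]
\end{prop}
\begin{proof}
We may assume $\e>0$. First let $B=B_3$. Apply Lemma \ref{twopoint} with $\delta=1$ and
\[q(x)=|x|^2,\qquad g(t)=2\e\big(1-\exp(-At)\big),\qquad A=2/\theta.\]
Here $g'D^2q=2g'I=\theta|g''|I$. On $\{s=0\}$ we have $g(s+q)\geq0$. On the rest of $\p Q$ we have $s+q\geq1$, so $g(s+q)\geq\e$. Thus the boundary inequality holds, and taking $x=0$ gives
\[v(se)-v(0)\leq(L+2A\e)s\quad\text{for }0\leq s\leq1.\]
For a general $B$ and $y\in\frac23B$, we rescale $B_{r/3}(y)$ to $B_3$ and find
\[v(y+se)-v(y)\leq(L+C\e/r)s\quad\text{for }0\leq s\leq r/9.\]
On a smaller ball, this inequality with $L=0$, $\e=\osc v$ and all $e$ shows that $v$ is locally Lipschitz. The bound for $D_ev$ follows.
\end{proof}

\begin{lem}[Gain from a single increment]\label{hopf}
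Let $v\in\cH(B_3)$ satisfy $D_ev\leq L$ a.e., where $|e|=1$. Let $0<\delta\leq1$ and $\eta>0$, and suppose that
\[v(x+e)-v(x)\leq L-\eta\quad\text{for }|x|\leq\delta.\]
Then $D_ev\leq L-c(n,k,\delta)\eta$ a.e. in $B_{\delta/2}$.
\end{lem}
\begin{proof}
Apply Lemma \ref{twopoint} with
\[q(x)=-|x|^2/\delta^2,\qquad g(t)=\eta\exp(-A)\big(1-\exp(At)\big),\qquad A=2/(\theta\delta^2).\]
Again $g'D^2q=\theta|g''|I$. If $s=0$ or $|x|=\delta$, then $s+q\leq0$ and $g(s+q)\geq0$. If $s=1$, then $g(s+q)\geq-\eta$. So the boundary inequality holds, and
\[v(se)-v(0)\leq Ls+g(s)\leq\big(L-A\exp(-A)\eta\big)s\quad\text{for }0\leq s\leq1.\]
The same argument applies with any center in $B_{\delta/2}$ and with $\delta/2$ in place of $\delta$. Indeed, it only involves the points $x+se$ with $|x|\leq\delta$ and $0\leq s\leq1$.
\end{proof}

Proposition \ref{stab} also yields the familiar local bound.

\begin{lem}\label{locbd}
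If $B$ has radius $r$ and $v\in\cH(B)$, then
\[\sup_{\frac34B}|v|+r\|Dv\|_{L^\infty(\frac12B)}\leq C\avg_B|v|.\]
\end{lem}
\begin{proof}
Let $B=B_1$ and $d(x)=\frac78-|x|$. Let $x_0$ maximize $d^n|v|$ over $\overline{B_{7/8}}$; we may assume that the maximum is positive. Put $d_0=d(x_0)$. Then $|v|\leq2^n|v(x_0)|$ in $B_{d_0/2}(x_0)$. By Proposition \ref{stab} with $L=0$, we have $|Dv|\leq C|v(x_0)|/d_0$ in $B_{d_0/3}(x_0)$. Hence $|v|\geq|v(x_0)|/2$ in $B_{cd_0}(x_0)$, and so $d_0^n|v(x_0)|\leq C\int_{B_1}|v|$. This bounds $|v|$ in $B_{3/4}$. One more application of Proposition \ref{stab} bounds $|Dv|$ in $B_{1/2}$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{cone}}\label{mainsec}

Let $u$ be a $k$-convex solution to (\ref{Hk}). For a ball $B\Subset\Omega$ of radius $r$, put
\[\kappa(B):=\big(r^{k-n}\mu(\overline B)\big)^{1/k}.\]
We replace $u$ in $B$ by a solution of the homogeneous equation. The difference of two replacements solves no uniformly elliptic equation, but it can be estimated by means of (\ref{superadd}).

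\begin{lem}[Replacements]\label{repl}
To each ball $B\Subset\Omega$ one can assign a function $H_Bu\in\cH(B)$ with the following properties, where $r$ is the radius of $B$.
\begin{enumerate}
\item[(i)] $H_Bu\geq u$ in $B$, and $\avg_B(H_Bu-u)\leq Cr\kappa(B)$.
\item[(ii)] If $B'\subset\frac12B$ is a ball of radius $r/4$, then
\[0\leq H_Bu-H_{B'}u\leq Cr\kappa(B)\quad\text{in }\tfrac34B'.\]
\end{enumerate}
\end{lem}
\begin{proof}
{\bf Step 1: $u$ is smooth.} For $\tau>0$, let $u_B^\tau$ be the classical solution to
\[S_k(D^2u^\tau_B)=\tau\quad\text{in }B,\qquad u^\tau_B=u\quad\text{on }\p B.\]
Let $x_B$ be the center of $B$, and let $q_B=(|x-x_B|^2-r^2)/2$. By Lemma \ref{comp} and (\ref{superadd}), for $0<\tau'<\tau$ we have
\[u_B^{\tau'}+\tau^{1/k}q_B\leq u_B^\tau\leq u_B^{\tau'}\quad\text{and}\quad u+\tau^{1/k}q_B\leq u_B^\tau.\]
Hence, as $\tau\to0$, the functions $u_B^\tau$ converge uniformly to a function $H_Bu\in\cH(B)$, and $H_Bu\geq u$. Lemma \ref{comp} also shows that $H_Bu$ is monotone in $u$, and that $H_{B'}u\leq H_Bu$ in $B'$.

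For $\sigma>0$, let $w$ be the classical solution to
\[S_k(D^2w)=S_k(D^2u)+\sigma\quad\text{in }B,\qquad w=0\quad\text{on }\p B.\]
By Lemma \ref{comp} and (\ref{superadd}), $u_B^\tau+w\leq u$ in $B$. Thus $H_Bu-u\leq|w|$, and (i) follows from Lemma \ref{L1} as $\sigma\to0$.

On $\p B'$, we have $u_B^\tau+w_{B'}^\tau\leq u=u_{B'}^\tau$. In $B'$, the left side is $k$-convex and its $k$-Hessian is at least $\tau$. So the inequality $u_B^\tau+w_{B'}^\tau\leq u_{B'}^\tau$ holds in $B'$. Letting $\tau\to0$, we get
\[H_Bu-H_{B'}u\leq-H_{B'}w\quad\text{in }B'.\]
Since $w\leq H_{B'}w\leq0$, Lemma \ref{locbd} gives
\[\sup_{\frac34B'}|H_{B'}w|\leq C\avg_{B'}|w|\leq C\avg_B|w|.\]
Now (ii) follows from Lemma \ref{L1} as $\sigma\to0$.

{\bf Step 2: the general case.} Let $u_m$ be mollifications decreasing to $u$. By weak continuity,
\[\limsup_{m\to\infty}\mu_k[u_m](\overline B)\leq\mu(\overline B).\]
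The functions $H_Bu_m$ decrease in $m$, and they are bounded in $L^1(B)$ by Step 1. By Lemma \ref{locbd}, they converge locally uniformly to a function $H_Bu\in\cH(B)$. Both (i) and (ii) pass to the limit.
\end{proof}

For $z\in\R^n$, define
\[h_B(z):=\esssup_{\frac12B}\,z\cdot D(H_Bu).\]
This is a convex function, positively homogeneous of degree one. Let $B'$ be as in Lemma \ref{repl}(ii), and let $|e|=1$. If $s\geq0$ and $y,y+se\in\frac34B'$, then
\[H_{B'}u(y+se)-H_{B'}u(y)\leq h_B(e)s+Cr\kappa(B).\]
Proposition \ref{stab}, applied in $\frac34B'$, gives the basic inequality
\begin{equation}\label{iter}
h_{B'}(e)\leq h_B(e)+C\kappa(B).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $x=0$, and write $\Lambda=\Lambda(0,R)$. For $j\geq0$, put
\[r_j=4^{-j-1}R,\quad B^j=B_{r_j},\quad v_j=H_{B^j}u,\quad h_j=h_{B^j},\quad\kappa_j=\kappa(B^j),\quad\sigma_j=\sum_{i\geq j}\kappa_i.\]
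Each $\kappa_j$ is at most $C$ times the part of the integral $\W(0,R)$ over $(2r_j,4r_j)$. Hence $\sigma_0\leq C\W(0,R)$.

By Lemma \ref{locbd} applied to $v_0-c$, and by Lemma \ref{repl}(i), we have $h_0(e)\leq C\Lambda$ for all unit vectors $e$. Summing (\ref{iter}) over the scales, we obtain
\begin{equation}\label{Lipj}
\|Dv_j\|_{L^\infty(\frac12B^j)}\leq C\Lambda\quad\text{for all }j\geq0.
\end{equation}

By (\ref{Lipj}) and Lemma \ref{repl}(i), $v_j(0)-\avg_{\frac12B^j}u\to0$. These averages converge to $u(0)$, because $u$ is subharmonic. Moreover, $0\leq v_j(0)-v_{j+1}(0)\leq Cr_j\kappa_j$ by Lemma \ref{repl}(ii). Therefore $u(0)$ is finite, and
\begin{equation}\label{center}
0\leq v_j(0)-u(0)\leq Cr_j\sigma_j.
\end{equation}
Given $0<|y|<R/8$, choose $j$ with $r_{j+1}/2\leq|y|<r_j/2$. Then
\[u(y)\leq v_j(y)\leq v_j(0)+C\Lambda|y|\leq u(0)+C\Lambda|y|.\]
This is (\ref{onesided}).

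Finally, $u\in W^{1,1}_{loc}$, so at almost every $x$ we have
\[\avg_{z\in B_r}|u(x+z)-u(x)-Du(x)\cdot z|=o(r).\]
At such a point, (\ref{onesided}) implies (\ref{gradest}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
We may assume that $x=0$ and $B_R\Subset\Omega$. We keep the notation of the previous proof, and let $M\geq1$ be a bound for the left side of (\ref{Lipj}).

{\bf Step 1: the candidate cone.} By (\ref{iter}), for each unit vector $e$ the sequence $h_j(e)+C\sigma_j$ is nonincreasing. It is bounded below by $-M$, and $\sigma_j\to0$. So $h_j$ converges to a convex, positively homogeneous function $h$. This is the support function of a compact convex set $K$.

{\bf Step 2: convergence of the replacements.} We claim that
\begin{equation}\label{blowup}
V_j(z):=\frac{v_j(r_jz)-v_j(0)}{r_j}\longrightarrow h(z)\quad\text{uniformly for }|z|\leq\tfrac16.
\end{equation}
The $V_j$ are uniformly Lipschitz, so it is enough to consider a fixed $z=te$, with $|e|=1$ and $0<t\leq\frac16$. We have $V_j(z)\leq h_j(z)$. If $V_j(z)$ does not converge to $h(z)$, then there is $\eta>0$ such that
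\[V_j(te)/t\leq h_j(e)-2\eta\quad\text{for infinitely many }j.\]
For these $j$, consider $\tilde v_j(y)=V_j(ty)/t$. It belongs to $\cH(B_3)$, is $M$-Lipschitz there, and satisfies $D_e\tilde v_j\leq h_j(e)$. With $\delta=\min\{1,\eta/(2M)\}$, we have
\[\tilde v_j(y+e)-\tilde v_j(y)\leq h_j(e)-\eta\quad\text{for }|y|\leq\delta.\]
Lemma \ref{hopf} provides $\eta'>0$, independent of $j$, such that
\[D_ev_j\leq h_j(e)-\eta'\quad\text{a.e. in }B_{\delta tr_j/2}.\]
Fix an integer $l\geq 1$ with $4^{-l}\leq\delta t/2$. By Lemma \ref{repl}(ii), $0\leq v_j-v_{j+l}\leq Cr_j\sigma_j$ in $\frac34B^{j+l}$. Applying Proposition \ref{stab} to $v_{j+l}$ in this ball, we find
\[h_{j+l}(e)\leq h_j(e)-\eta'+C4^l\sigma_j.\]
Letting $j\to\infty$ gives $h(e)\leq h(e)-\eta'$. This contradiction proves (\ref{blowup}).

{\bf Step 3: the expansion of $u$.} By (\ref{blowup}) and (\ref{center}),
\[v_j=u(0)+h+o(r_j)\quad\text{uniformly in }\overline{B_{r_j/6}}.\]
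Also $u\leq v_j$ and $\avg_{B^j}(v_j-u)=o(r_j)$. Both asymptotic statements of the theorem follow, with $K_0=K$. The first of them determines $h$, so $K$ is unique.

{\bf Step 4: the dimension.} By (\ref{blowup}), $h\in\cH(B_{1/6})$. Suppose that $\dim K\geq k$. Write $z=(z',z'')\in\R^k\times\R^{n-k}$. After a rotation, we have $h(z)\geq b\cdot z+\eta|z'|$ for some $b\in\R^n$ and $\eta>0$. For large $N$, the Hessian of
\[\phi(z)=b\cdot z+N|z'|^2-|z''|^2\]
lies in the interior of $\Gamma_k$. If $\rho<\min\{\eta/N,1/6\}$, then $h>\phi$ on $\p B_\rho$. Lemma \ref{comp}, applied to the smooth functions that approximate $h$, gives
\[h-\phi\geq\min_{\p B_\rho}(h-\phi)>0\quad\text{in }B_\rho.\]
But $h(0)=\phi(0)$. Hence $\dim K\leq k-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CZ}]
The statements are local, so in estimating $\W$ we may restrict $\mu$ to a compact set.

For (i) and (ii), we follow Hedberg \cite{H}. In case (i), let $p=1$ and let $N$ be the mass of $\mu$. In case (ii), let $N=\|f\|_{L^p}$. If $\mathcal M\mu$ is the Hardy-Littlewood maximal function, then
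\[\mu(B_r(x))\leq C\min\{r^n\mathcal M\mu(x),\,Nr^{n-n/p}\}.\]
Splitting the integral at $r=(N/\mathcal M\mu(x))^{p/n}$, we obtain
\[\W(x,R)\leq C(n,k,p)N^{p/n}(\mathcal M\mu(x))^{\frac{n-kp}{nk}}.\]
Now (i) and (ii) follow from (\ref{gradest}) and the maximal theorem.

For (iii), we have $\mu(B_r(x))\leq|B_r|f^{**}(|B_r|)$. Thus
\begin{equation}\label{rearr}
\W(x,R)\leq C\int_0^{|B_R|}\big(s^{k/n}f^{**}(s)\big)^{1/k}\frac{ds}{s},
\end{equation}
and the right side tends to $0$ with $R$. By (\ref{onesided}), used at both $x$ and $y$, the function $u$ is locally Lipschitz. The expansion in Theorem \ref{cone} then holds uniformly, and not only in the mean.

Fix $x$, and let $B^j$, $h_j$, $\kappa_j$ be the objects centered at $x$ from the proofs above. For $|y-x|<r_j/4$, we apply (\ref{iter}) along the chain $B^j,\,B_{r_j/4}(y),\,B_{r_j/16}(y),\dots$ and get
\[h_y(e)\leq h_j(e)+C\kappa_j+C\W(y,r_j)\quad\text{for }|e|=1.\]
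By (\ref{rearr}), the right side tends to $h_x(e)$ as $j\to\infty$, uniformly in $e$ and $y$. This is the upper semicontinuity of $K_x$. The last assertion holds because $u$ is differentiable at $x$ exactly when $K_x$ is a point.
\end{proof}

\section{Global Lipschitz estimates}\label{bdry}

In this section $k\geq2$, and we write $x=(x',x_n)$. Near the boundary, the relevant sets are caps of depth $t$ and width $\sqrt t$. We first prove a maximum principle that is uniform on such thin sets. For $k=n$, it follows from the Aleksandrov estimate. For general $k$, we combine an integration by parts due to B\l ocki \cite{B} with Moser iteration.

\begin{lem}[Estimate on thin ellipsoids]\label{ell}
Let $n/2<p<\infty$, and let
\[E=\{|x'|^2/\ell^2+x_n^2/\rho^2<1\},\qquad \ell,\rho>0.\]
If $w\in C^\infty(\overline E)$ is $k$-convex, $w=0$ on $\p E$, and $f=S_k(D^2w)$, then
\[\sup_E|w|^k\leq C(n,k,p)\,\rho^2\ell^{2k-2}\big(\avg_Ef^p\big)^{1/p}.\]
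\end{lem}
\begin{proof}
Let $z=-w\geq0$ and $\phi=(|x'|^2/\ell^2+x_n^2/\rho^2-1)/2$. Write $[u_1,\dots,u_k]$ for the polarization of $S_k$ evaluated at $D^2u_1,\dots,D^2u_k$. It has the form $T^{ij}D_{ij}u_1$, where $T$ depends on $u_2,\dots,u_k$ and is divergence free. The matrix $T$ is nonnegative when these functions are $k$-convex.

Let each of $u_2,\dots,u_k$ be $w$ or $\phi$. Since $-1\leq\phi\leq0$, for $m\geq1$ we have
\[\int_Ez^{m+1}T^{ij}D_{ij}\phi=\int_E\phi\,T^{ij}D_{ij}(z^{m+1})\leq(m+1)\int_Ez^mT^{ij}D_{ij}w.\]
Using this $k-1$ times, we obtain for $\gamma\geq k+1$
\begin{equation}\label{blocki}
\int_Ez^{\gamma-1}[w,\phi,\dots,\phi]\leq\gamma^{k-1}\int_Ez^{\gamma-k}f.
\end{equation}

Now $k[w,\phi,\dots,\phi]=a^{ij}D_{ij}w$, where $a^{ij}=S_k^{ij}(D^2\phi)$ is a constant diagonal matrix. Because $k\geq2$,
\[a^{ij}\xi_i\xi_j\geq\rho^{-2}\ell^{2-2k}\big(\ell^2|\xi'|^2+\rho^2\xi_n^2\big).\]
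We integrate by parts on the left side of (\ref{blocki}), and pass to the coordinates $(x'/\ell,x_n/\rho)$, in which $E$ is the unit ball. With $\tilde f=\rho^2\ell^{2k-2}f$, this gives
\[\int_{B_1}|Dz^{\gamma/2}|^2\leq C\gamma^k\int_{B_1}z^{\gamma-k}\tilde f.\]

From now on, norms are taken with respect to the normalized measure on $B_1$, and constants may depend on $p$. If $f\equiv0$, then $w\equiv0$. Otherwise, multiplying $w$ by a constant, we may assume that $\|\tilde f\|_p=1$. Let $p'=p/(p-1)$. Since $p>n/2$, there is $\chi>p'$ with $H^1_0(B_1)\subset L^{2\chi}(B_1)$. The Sobolev and H\"older inequalities give
\[\|z\|_{\chi\gamma}^\gamma\leq C\gamma^k\|z\|_{p'\gamma}^{\gamma-k}.\]
Taking $\gamma=k+1$, we get $\|z\|_{\chi(k+1)}\leq C$. The numbers $N_\gamma=\max\{1,\|z\|_{p'\gamma}\}$ satisfy
\[N_{\gamma\chi/p'}\leq(C\gamma^k)^{1/\gamma}N_\gamma.\]
Iterating from $\gamma=k+1$ yields $\sup z\leq C$.
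\end{proof}

\begin{rem}\label{approx}
Let $u_1,u_2$ be classical solutions to (\ref{Dir}) with right sides $f_1,f_2$, and let $n/2<p<\infty$. Compare $u_1$ with $u_2+w$, where $w$ is a classical solution with zero boundary values on a ball containing $\overline\Omega$, and $S_k(D^2w)\geq|f_1-f_2|$ in $\Omega$. Lemmas \ref{comp} and \ref{ell} and symmetry give
\[\|u_1-u_2\|_{L^\infty(\Omega)}\leq C(n,k,p,\Omega)\|f_1-f_2\|^{1/k}_{L^p(\Omega)}.\]
Hence, for $0\leq f\in L^p(\Omega)$, the solution to (\ref{Dir}) exists. It is the uniform limit of the classical solutions for any smooth positive $f_m\to f$ in $L^p(\Omega)$; compare \cite{T2}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{global}]
We may assume that $p<\infty$. In this proof, constants may also depend on $p$ and $\Omega$. Let $d(x)=\dist(x,\p\Omega)$.

Let $\varrho$ be the classical solution to $S_k(D^2\varrho)=1$ in $\Omega$ with $\varrho=0$ on $\p\Omega$. Then $0\leq-\varrho\leq Cd$, and $D\varrho\neq0$ on $\p\Omega$ by Hopf's lemma. The matrices $D^2\varrho$ stay in a compact subset of the interior of $\Gamma_k$.

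Fix a boundary point. Choose coordinates so that this point is the origin and the positive $x_n$-axis is the inner normal. For a small $\e_0=\e_0(n,k,\Omega)>0$, the function
\[b(x):=\e_0|x|^2-\varrho(x)\]
is nonnegative, and $-b$ is $k$-convex. Put
\[\Omega_t=\{x\in\Omega:b(x)<t\},\qquad0<t\leq t_0:=1+\max_{\overline\Omega}b.\]
In $\Omega_t$, we have $|x|^2\leq Ct$ and $|\varrho|\leq t$. Taylor's formula for $\varrho$ at the origin then gives $|x_n|\leq Ct$. So $\overline{\Omega_t}$ lies in an ellipsoid $E_t$ as in Lemma \ref{ell}, with
\begin{equation}\label{cap}
\ell=C\sqrt t,\qquad\rho=Ct,\qquad|E_t|=Ct^{\frac{n+1}{2}}.
\end{equation}

{\bf Step 1: linear growth at the boundary.} Let $p>\frac{n+1}{2}$. By Remark \ref{approx}, it is enough to prove (i) for smooth positive $f$. Write $N=\|f\|_{L^p(\Omega)}^{1/k}$, and let $u_0$ be the classical solution with zero boundary values.

Choose a smooth positive function $\hat f$ on $\overline{E_t}$ with $\hat f\geq f$ in $\Omega_t$ and $\|\hat f\|_{L^p(E_t)}\leq2N^k$. Let $w_t$ be the classical solution in $E_t$ with right side $\hat f$ and zero boundary values. By Lemma \ref{ell} and (\ref{cap}),
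\[|w_t|\leq CNt^{1+\beta},\quad\text{where }\beta=\frac1k\Big(1-\frac{n+1}{2p}\Big)>0.\]
Let $M(t)=\sup_{\Omega_t}|u_0|$. At each point of $\p\Omega_t$, either $u_0=0$ or $b=t$. Thus Lemma \ref{comp} gives
\[w_t-\frac{M(t)}{t}\,b\leq u_0\leq0\quad\text{in }\Omega_t.\]
Restricting this to $\Omega_{t/2}$, we find
\[\frac{M(t/2)}{t/2}\leq\frac{M(t)}{t}+CNt^\beta.\]
Since $\Omega_{t_0}=\Omega$ and $u_0\geq w_{t_0}$, we also have $M(t_0)\leq CN$. Summation over $t=2^{-j}t_0$ yields $M(t)\leq CNt$ for all $t\leq t_0$. Given $x\in\Omega$, we take as origin a nearest boundary point, so that $b(x)\leq Cd(x)$. We conclude that
\[|u_0|\leq CNd\quad\text{in }\Omega.\]

{\bf Step 2: proof of (i).} With $A=C\|\varphi\|_{C^2(\overline\Omega)}$, both functions $A\varrho\pm\varphi$ are $k$-convex. Lemma \ref{comp} gives $u\geq u_0+\varphi+A\varrho$. The function $u-\varphi+A\varrho$ is subharmonic and vanishes on $\p\Omega$, so $u\leq\varphi-A\varrho$. Hence
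\[|u-\varphi|\leq C(N+A)d\quad\text{in }\Omega.\]
Since $p>\frac{n+1}{2}>\frac nk$, H\"older's inequality gives $\W(x,d(x))\leq CN$. Theorem \ref{main}, with $R=d(x)$ and $c=\varphi(x)$, now gives $|Du(x)|\leq C(N+A)$.

{\bf Step 3: proof of (ii).} We use a non-convex supersolution modeled on those in \cite{Le}. Choose $N_1$ large and $t_1\in(0,1)$ small so that
\[G:=\{N_1|x'|^2<x_n<t_1\}\subset\Omega.\]
In $G$, we have $b\leq Cx_n$. Let $A_1=e^e(t_0+2)$, and for $0<t\leq t_0+2$ define
\[\lambda(t)=\log\log(A_1/t)\geq1,\qquad F(t)=-\lambda'(t)=\frac{1}{t\log(A_1/t)}.\]
The function $F$ is decreasing, $tF(t)$ is increasing, and $\lambda\leq CF$.

Put $f=F(b)$. By (\ref{cap}),
\[\int_\Omega f^{\frac{n+1}{2}}\leq C\sum_{j\geq1}j^{-\frac{n+1}{2}}<\infty.\]
For $0<\delta<1$, let $u_\delta$ be the classical solution with right side $f_\delta=F(b+\delta)$ and zero boundary values. By Remark \ref{approx}, $u_\delta$ converges uniformly to the solution $u$ for $f$ as $\delta\to0$. In $G$, we have $f_\delta\geq cF(x_n+\delta)$.

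For $\e>0$, consider
\[\psi(x)=(N_1|x'|^2-x_n)\,g(x_n+\delta),\quad\text{where }g(t)=\e\big[\lambda(t)^{1/k}-\lambda(t_1+\delta)^{1/k}\big].\]
This function is smooth on $\overline G$ and vanishes on $\p G$. At $t=x_n+\delta$, we have
\[0\leq g\leq\e\lambda^{1/k}\quad\text{and}\quad|g'|+t|g''|\leq C\e\lambda^{\frac1k-1}F.\]
Therefore
\[|\psi_{nn}|=\big|-2g'+(N_1|x'|^2-x_n)g''\big|\leq C\e\lambda^{\frac1k-1}F\quad\text{in }G.\]
With $\alpha=2N_1g\geq0$, a computation gives
\begin{align*}
S_k(D^2\psi)&=\binom{n-1}{k}\alpha^k+\binom{n-1}{k-1}\alpha^{k-1}\psi_{nn}-\binom{n-2}{k-2}\alpha^{k-2}\big(2N_1|x'|g'\big)^2\\
&\leq C\e^k(\lambda+F)\leq C\e^kF(x_n+\delta).
\end{align*}
For a small $\e$ independent of $\delta$, this is at most $f_\delta$. Since $u_\delta\leq0=\psi$ on $\p G$, Lemma \ref{comp} gives $u_\delta\leq\psi$ in $G$. Letting $\delta\to0$, we obtain
\[\frac{|u(0,x_n)|}{x_n}\geq\e\big[\lambda(x_n)^{1/k}-\lambda(t_1)^{1/k}\big]\longrightarrow\infty\quad\text{as }x_n\to0^+.\]
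So $u$ is not Lipschitz at the origin.
\end{proof}

\begin{rem}
At the points of $\p G$ with $x_n=t_1$ and $x'\neq0$, we have $\alpha=0$ and $S_2(D^2\psi)<0$. Thus $\psi$ is not $k$-convex in $G$, and Step 3 needs Lemma \ref{comp} in the form stated.
\end{rem}

\section{Further remarks on the optimality of the potential}\label{optsec}

For $k<n$, the function $|x|$ is strictly $k$-convex away from the origin. This leaves room for the slope of a solution to drift by a fixed multiple of $\kappa(B_r)$ at every scale, always in the same direction. The sum that appears in the proof of Theorem \ref{main} is then unavoidable.

\begin{proof}[Proof of Proposition \ref{opt}]
Write $r=|x|$ and $\ell=\log(1/r)$, and let
\[u(x)=\frac r\ell+\e x_1\log\ell,\qquad u(0)=0.\]
For small $r>0$,
\[D^2u=\frac{1}{r\ell}\big[\Pi+O(1/\ell)+O(\e)\big],\]
where $\Pi$ is the orthogonal projection onto $x^\perp$. Since $\Pi$ has rank $n-1\geq k$, it lies in the interior of $\Gamma_k$. So for a small $\e>0$ and a small ball $B$, the function $u$ is $k$-convex in $B\setminus\{0\}$, and
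\[f:=S_k(D^2u)\leq C(r\ell)^{-k}.\]

As $t\to0^+$, we have $u(t,0,\dots,0)/t\to\infty$. Hence $Du$ is unbounded near the origin. It also follows that no polynomial touches $u$ from above there, so $u$ is $k$-convex in $B$. By (\ref{CLN}),
\[\mu_k[u](B_r)\leq Cr^{n-k}(\log\ell)^k\longrightarrow0\quad\text{as }r\to0.\]
Thus $\mu=\mu_k[u]=f\,dx$ in $B$.

Extend $f$ by zero outside $B$. For small $s$, we have
\[s^{k/n}f^{**}(s)\leq C\big(\log(1/s)\big)^{-k},\]
while $s^{k/n}f^{**}(s)\leq Cs^{k/n-1}$ for large $s$. Therefore $f\in L^{n/k,\gamma}(B)$ whenever $k\gamma>1$. The bound for the potentials follows from $\mu(B_r(x)\cap B)\leq|B_r|f^{**}(|B_r|)$.
\end{proof}

\begin{thebibliography}{99999}
\bibitem[B]{B} B\l ocki, Z. Estimates for the complex Monge-Amp\`ere operator. {\it Bull. Polish Acad. Sci. Math.} {\bf 41} (1993), 151--157.
\bibitem[CNS]{CNS} Caffarelli, L.; Nirenberg, L.; Spruck, J. The Dirichlet problem for nonlinear second order elliptic equations, III: Functions of the eigenvalues of the Hessian. {\it Acta Math.} {\bf 155} (1985), 261--301.
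\bibitem[CW]{CW} Chou, K.-S.; Wang, X.-J. A variational theory of the Hessian equation. {\it Comm. Pure Appl. Math.} {\bf 54} (2001), 1029--1064.
\bibitem[DKM]{DKM} Daskalopoulos, P.; Kuusi, T.; Mingione, G. Borderline estimates for fully nonlinear elliptic equations. {\it Comm. Partial Differential Equations} {\bf 39} (2014), 574--590.
\bibitem[DM]{DM} Duzaar, F.; Mingione, G. Gradient estimates via non-linear potentials. {\it Amer. J. Math.} {\bf 133} (2011), 1093--1149.
\bibitem[Ga]{Ga} G\aa rding, L. An inequality for hyperbolic polynomials. {\it J. Math. Mech.} {\bf 8} (1959), 957--965.
\bibitem[Gu]{Gu} Gu, C. Uniqueness and sharp boundary estimates for degenerate Monge-Amp\`ere equations with singular measures, arXiv:2609.27341.
\bibitem[H]{H} Hedberg, L. I. On certain convolution inequalities. {\it Proc. Amer. Math. Soc.} {\bf 36} (1972), 505--510.
\bibitem[IL]{IL} Ishii, H.; Lions, P.-L. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. {\it J. Differential Equations} {\bf 83} (1990), 26--78.
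\bibitem[KM]{KM} Kilpel\"ainen, T.; Mal\'y, J. The Wiener test and potential estimates for quasilinear elliptic equations. {\it Acta Math.} {\bf 172} (1994), 137--161.
\bibitem[KuM]{KuM} Kuusi, T.; Mingione, G. Linear potentials in nonlinear potential theory. {\it Arch. Ration. Mech. Anal.} {\bf 207} (2013), 215--246.
\bibitem[La]{La} Labutin, D. A. Potential estimates for a class of fully nonlinear elliptic equations. {\it Duke Math. J.} {\bf 111} (2002), 1--49.
\bibitem[Le]{Le} Le, N. Q. Remarks on sharp boundary estimates for singular and degenerate Monge-Amp\`ere equations. {\it Commun. Pure Appl. Anal.} {\bf 22} (2023).
\bibitem[LR]{LR} Lindvall, T.; Rogers, L. C. G. Coupling of multidimensional diffusions by reflection. {\it Ann. Probab.} {\bf 14} (1986), 860--872.
\bibitem[M]{M} Mingione, G. Gradient potential estimates. {\it J. Eur. Math. Soc.} {\bf 13} (2011), 459--486.
\bibitem[N]{N} Nie, X. (In)finiteness of slopes for Monge-Amp\`ere equations at flat boundary pieces, arXiv:2610.12165.
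\bibitem[R]{R} Reilly, R. C. On the Hessian of a function and the curvatures of its graph. {\it Michigan Math. J.} {\bf 20} (1973), 373--383.
\bibitem[S]{S} Stein, E. M. Editor's note: the differentiability of functions in $\R^n$. {\it Ann. of Math. (2)} {\bf 113} (1981), 383--385.
\bibitem[T1]{T1} Trudinger, N. S. On the Dirichlet problem for Hessian equations. {\it Acta Math.} {\bf 175} (1995), 151--164.
\bibitem[T2]{T2} Trudinger, N. S. Weak solutions of Hessian equations. {\it Comm. Partial Differential Equations} {\bf 22} (1997), 1251--1261.
\bibitem[TW1]{TW1} Trudinger, N. S.; Wang, X.-J. Hessian measures I. {\it Topol. Methods Nonlinear Anal.} {\bf 10} (1997), 225--239.
\bibitem[TW2]{TW2} Trudinger, N. S.; Wang, X.-J. Hessian measures II. {\it Ann. of Math. (2)} {\bf 150} (1999), 579--604.
\bibitem[W]{W} Wang, X.-J. The $k$-Hessian equation. In: {\em Geometric analysis and PDEs}, 177--252, Lecture Notes in Math., 1977, Springer, Dordrecht, 2009.
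\end{thebibliography}

\end{document}
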